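\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\def\R{{\bf R}}
\def\Z{{\bf Z}}
\def\N{{\bf N}}
\def\Q{{\bf Q}}
\def\F{{\bf F}}
\def\Sg{{\Sigma}}
\def\cH{{\cal H}}
\def\cT{{\cal T}}
\def\cS{{\cal S}}
\def\cC{{\cal C}}
\def\cG{{\cal G}}
\def\cR{{\cal R}}
\def\SH{{\rm SH}}
\def\rank{{\rm rank}}
\def\hb{\vrule height0.18cm width0.14cm $\,$}

\title{The multiplicity conjecture for non-degenerate star-shaped hypersurfaces in $\R^{6}$ and $\R^{8}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
{\it We show that a non-degenerate $C^3$ compact star-shaped hypersurface in $\R^{2n}$ always carries at least $\min\{n,4\}$ prime closed characteristics. Nothing is assumed about indices or mean indices, and the bound is sharp in $\R^6$ and $\R^8$. The proof rests on a structure theorem valid for all $n$: if the number of prime closed characteristics is finite, then all mean indices are positive, and the Morse series is a finite sum of shifted copies of the Morse series of an irrational ellipsoid. We also obtain new sufficient conditions for the bound $n$ in every dimension.}
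\end{abstract}

\section{Introduction and main results}

Let $n\ge2$, and write $\cH_{st}(2n)$ for the set of compact $C^3$ hypersurfaces in $\R^{2n}$ which meet each ray from the origin exactly once and transversally. For $\Sg\in\cH_{st}(2n)$ and $y\in\Sg$, let $N_\Sg(y)$ be the normal vector with $N_\Sg(y)\cdot y=1$, and let $J$ be the standard symplectic matrix. A {\it closed characteristic} on $\Sg$ is a pair $(\tau,y)$ with $\tau>0$ and
\begin{equation}
\dot y=JN_\Sg(y),\qquad y(\tau)=y(0). \label{1.1}
\end{equation}
Solutions differing by a time shift are identified. We call $(\tau,y)$ {\it prime} when $\tau$ is the least period of $y$, and write $y^m=(m\tau,y)$ for its iterates. The set of prime closed characteristics is denoted by $\cT(\Sg)$. The hypersurface is {\it non-degenerate} when, for every closed characteristic, prime or iterated, the Floquet multiplier $1$ has algebraic multiplicity exactly $2$.

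An irrational ellipsoid has exactly $n$ prime closed characteristics. The multiplicity conjecture says that this is the least possible number:
\begin{equation}
{}^{\#}\cT(\Sg)\ge n,\qquad\forall\,\Sg\in\cH_{st}(2n). \label{1.2}
\end{equation}

The first closed characteristic was found in 1978 by P. Rabinowitz \cite{Rab} and, for convex $\Sg$, by A. Weinstein \cite{Wei}. In \cite{LoZ} of 2002, Y. Long and C. Zhu obtained $[n/2]+1$ of them on strictly convex hypersurfaces, and $n$ on non-degenerate ones. In \cite{CGG1} of 2024, E. \c{C}ineli, V. Ginzburg and B. G\"urel established (\ref{1.2}) for all smooth dynamically convex $\Sg$. The case $n=2$ was settled without convexity by D. Cristofaro-Gardiner and M. Hutchings in \cite{CGH} of 2016.

For $n\ge3$ and general non-degenerate $\Sg$, X. Hu and Y. Long proved ${}^{\#}\cT(\Sg)\ge2$ in \cite{HuL} of 2002. To our knowledge, every larger bound obtained since then needs some further hypothesis. In \cite{GuK} of 2016, J. Gutt and J. Kang proved (\ref{1.2}) when all Conley-Zehnder indices are at least $n-1$. In \cite{DLLW1}, \cite{GGM} and \cite{DLLW2} of 2018--2024, this was weakened to the requirement that no mean index vanishes and that a few small indices do not occur. In \cite{DLLQW} of 2024, H. Duan, H. Liu, Y. Long, Z. Qi and W. Wang proved (\ref{1.2}) for $n=3$ when one of the two values $0$ and $-1$ is not the Maslov-type index of any prime closed characteristic. Further results excluding particular indices were given in 2026 by M. Abreu and L. Macarini \cite{AbM} and by P. Liu \cite{Liu}. In the same year, \c{C}ineli, Ginzburg and G\"urel \cite{CGG2} showed that on a smooth non-degenerate $\Sg$ a negative mean index forces ${}^{\#}\cT(\Sg)=\infty$, and Z. Fan and Z. Zhao \cite{FaZ} proved (\ref{1.2}) for non-degenerate $\Sg$ whose mean indices are all at least $1$.

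Our main result has no index hypothesis.

\medskip

{\bf Theorem 1.1.} {\it Every non-degenerate $\Sg\in\cH_{st}(2n)$ satisfies
$$ {}^{\#}\cT(\Sg)\ge\min\{n,4\}. $$
In particular, the conjecture (\ref{1.2}) is true for all non-degenerate star-shaped hypersurfaces in $\R^6$ and in $\R^8$.}

\medskip

We deduce it from a description of the indices which is valid in all dimensions. Let $\Sg$ be non-degenerate and $(\tau,y)\in\cT(\Sg)$. Denote by $i(y,m)$ the Maslov-type index of $y^m$, by $\mu(y^m)=i(y,m)+1$ its Conley-Zehnder index, and by $\hat i(y)=\lim_{m\to\infty}\mu(y^m)/m$ the mean index. The iterate $y^m$ is {\it good} if $\mu(y^m)-\mu(y)$ is even, and {\it bad} otherwise. The set $\cG(y)=\{m\in\N\mid y^m\mbox{ is good}\}$ is either $\N$ or $2\N-1$. In the second case $y$ is called {\it alternating}. The average Euler characteristic $\hat\chi(y)$ equals $\frac12(-1)^{\mu(y)-n-1}$ if $y$ is alternating, and $(-1)^{\mu(y)-n-1}$ if it is not.

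We put two elements $(\tau,y)$ and $(\tau',y')$ of $\cT(\Sg)$ in the same {\it class} when
$$ \hat i(y)/\tau=\hat i(y')/\tau'\qquad\mbox{and}\qquad\mu(y)\equiv\mu(y')\pmod 2. $$

{\bf Theorem 1.2.} {\it Let $\Sg\in\cH_{st}(2n)$ be non-degenerate with ${}^{\#}\cT(\Sg)<\infty$.

(i) Every closed characteristic on $\Sg$ has positive mean index.

(ii) For every class $\cC$ there are an integer $D=D_\cC\ge1$ and integers $n_1,\ldots,n_D$ such that
\begin{equation}
M_\cC(z):=\sum_{y\in\cC}\ \sum_{m\in\cG(y)}z^{\mu(y^m)}=\sum_{l=1}^{D}\frac{z^{n_l+1}}{1-z^2}. \label{1.3}
\end{equation}
They satisfy
\begin{equation}
\sum_{y\in\cC}\frac{|\hat\chi(y)|}{\hat i(y)}=\frac{D}{2},\qquad
\sum_{l=1}^Dn_l={}^{\#}\{y\in\cC\mid y\mbox{ is not alternating}\}. \label{1.4}
\end{equation}

(iii) If a class $\cC$ has only one element $y$, then $D_\cC=1$, $\hat i(y)\in\{1,2\}$, and $\mu(y^m)=m\hat i(y)$ for all $m\in\cG(y)$.}

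\medskip

Conjecture 1.5 of \cite{DLLW2} predicts that no mean index vanishes when ${}^{\#}\cT(\Sg)<\infty$. It was proved there for non-degenerate $\Sg\subset\R^6$, and part (i) proves it for non-degenerate $\Sg$ in every dimension. The absence of negative mean indices is due to \cite{CGG2} for smooth $\Sg$. Part (ii) refines the resonance identity $\sum\hat\chi(y)/\hat i(y)=\frac12$ of \cite{Vit1} and \cite{LLW}: each class separately contributes a multiple of $\frac12$.

\medskip

{\bf Theorem 1.3.} {\it A non-degenerate $\Sg\in\cH_{st}(2n)$ satisfies ${}^{\#}\cT(\Sg)\ge n$ under any one of the following conditions.

(i) Some prime closed characteristic has Floquet multipliers $1,1,e^{\pm2\pi\sqrt{-1}\theta_1},\ldots,e^{\pm2\pi\sqrt{-1}\theta_{n-1}}$, where the real numbers $1,\theta_1,\ldots,\theta_{n-1}$ are linearly independent over $\Q$.

(ii) The ratios $\hat i(y)/\tau$ of the prime closed characteristics with $\hat\chi(y)<0$ are pairwise distinct.

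(iii) No prime closed characteristic has $\hat\chi(y)<0$ and $0<\hat i(y)<1$.

(iv) Some non-negative integer is not the Maslov-type index of any good iterate.}

\medskip

Part (iii) is Theorem 1.1 of \cite{FaZ} with its positivity hypothesis removed. We do not prove (\ref{1.2}) for all non-degenerate $\Sg$ when $n\ge5$. Remark 4.7 shows that Theorem 1.2 and the Morse inequalities alone cannot produce a fifth closed characteristic.

The proofs go as follows. If $\cT(\Sg)$ is finite, the dimension of the filtered symplectic homology over $\F_p$ is a bounded function of the period. By the Smith inequality it does not decrease when the period is multiplied by $p$. The use of these two facts, together with index recurrence, is due to \c{C}ineli, Ginzburg and G\"urel \cite{CGG1}, \cite{CGG2}, and the ratios $\hat i(y)/\tau$ already appear in \cite{EkH}. In the dynamically convex case the dimension is $1$ by \cite{CGG1}. We do not determine it, and work instead on long intervals where it is maximal. By perturbing one period at a time and using the circle action, we show that on these intervals each good iterate of index $\mu$ and multiplicity prime to $p$ replaces a homology class of degree $\mu-1$ by one of degree $\mu+1$ (Lemma 4.1). For large $p$, index recurrence carries this information back to the low iterates and gives (\ref{1.3}) (Lemma 4.2). A Diophantine argument then shows that a class with $D_\cC\ge2$ has at least two elements (Lemmas 3.3 and 4.4), and the Morse inequalities finish the proof.

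Below, $\N$ is the set of positive integers and $\F_p$ is the field with $p$ elements. For $a\in\R$ we write $[a]$ for its integer part, $\{a\}=a-[a]$, $\|a\|$ for its distance to $\Z$, and $e(a)=e^{2\pi\sqrt{-1}a}$. The period of a closed characteristic $x$ is $\tau(x)$, and $\cS(\Sg)$ is the set of all periods, those of iterates included. An {\it exponent} of a Laurent polynomial is a degree in which its coefficient is non-zero.

\section{Morse theory and symplectic homology for closed characteristics on star-shaped hypersurfaces in $\R^{2n}$}

This section collects the homological tools for Section 4. They will be applied under the following condition.

\medskip

(F) {\bf $\Sg\in\cH_{st}(2n)$ is non-degenerate, and $\cT(\Sg)=\{(\tau_j,y_j)\}_{1\le j\le q}$ is finite.}

\medskip

Here $q\ge1$ by \cite{Rab}. Under (F) we put
$$ \cS=\cS(\Sg),\qquad\hat\tau=\min_j\tau_j,\qquad s_j=\hat i(y_j)/\tau_j,\qquad\bar s=\max_j|s_j|. $$
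We state the equivariant Morse inequalities in terms of $\mu$, which exceeds the Viterbo index by $n+1$.

\medskip

{\bf Theorem 2.1.} (cf. \cite{Vit1}, Section 6 of \cite{LLW}, and (2.12) of \cite{DLLQW}) {\it Assume (F) and $\hat i(y_j)>0$ for all $j$. Let $M_k$ be the number of good iterates with Conley-Zehnder index $k$. Let $b_k=1$ for $k=n+1,n+3,\ldots$, and $b_k=0$ otherwise. Then there are integers $U_k\ge0$ with}
\begin{equation}
M_k=b_k+U_k+U_{k-1},\qquad\forall\,k\in\Z. \label{2.1}
\end{equation}

The vector field in (\ref{1.1}) is the Reeb field of the contact form $\alpha=(Jy\cdot dy)|_\Sg$. Fix an odd prime $p$. For a $C^\infty$ star-shaped hypersurface $\Sg$ and $t\in(0,\infty)\setminus\cS(\Sg)$, let $\SH^t(\Sg)$ be the symplectic homology of the enclosed domain with action less than $t$ and coefficients in $\F_p$. It is a finite-dimensional $\Z$-graded vector space; our grading is that of Section 2 of \cite{CGG1}. For $0<a<b$ outside $\cS(\Sg)$ there is an exact sequence, natural in $a$ and $b$,
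\begin{equation}
\cdots\longrightarrow\SH^a_k(\Sg)\longrightarrow\SH^b_k(\Sg)\longrightarrow\SH^{(a,b)}_k(\Sg)
\stackrel{\delta}{\longrightarrow}\SH^a_{k-1}(\Sg)\longrightarrow\cdots. \label{2.2}
\end{equation}
In particular,
\begin{equation}
\dim\SH^b(\Sg)=\dim\SH^a(\Sg)+\dim\SH^{(a,b)}(\Sg)-2\,\rank\,\delta. \label{2.3}
\end{equation}
We need the following known properties.

\medskip

{\bf Theorem 2.2.} {\it Let $\Sg\in\cH_{st}(2n)$ be smooth, and let $a<b$ and $t$ be positive numbers outside $\cS(\Sg)$.

(S1) If $t<\min\cS(\Sg)$, then $\SH^t(\Sg)=\F_p$, in degree $n$. If $(a,b)$ contains no period, then $\SH^{(a,b)}(\Sg)=0$. If it contains exactly one period $c$, and the closed characteristics of period $c$ are non-degenerate, then $\SH^{(a,b)}(\Sg)=\bigoplus_{\tau(x)=c}\SH(x)$. Here $\SH(x)=0$ for bad $x$. For good $x$, the space $\SH(x)$ has a basis $\check x,\hat x$ of degrees $\mu(x)$ and $\mu(x)+1$.

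(S2) Along a smooth family of star-shaped hypersurfaces for which $a$ and $b$ are never periods, the continuation maps identify the sequences (\ref{2.2}).

(S3) Loop rotation induces an operator $\Delta$ of degree $1$ on the spaces in (\ref{2.2}), which commutes with $\delta$ up to sign. If a good $x$ in (S1) is the $m$-th iterate of a prime closed characteristic, then $\Delta\check x=\pm m\hat x$.

(S4) If $\Sg$ lies in the ball of radius $R$, there is a constant $C_0$, depending only on $R$, such that $\SH^a(\Sg)\to\SH^b(\Sg)$ vanishes whenever $b-a>C_0$.

(S5) (Smith inequality) If $pt\notin\cS(\Sg)$, then $\dim\SH^{pt}(\Sg)\ge\dim\SH^t(\Sg)$.}

\medskip

For (S1) and (S2) see \cite{CFHW}, \cite{Vit2} and \cite{BO1}. For (S3) see \cite{BO2}, \cite{Gut} and \cite{Zha}. Property (S5) is due to \cite{ShZ}, following \cite{Sei} for $p=2$, and (S4) is due to \cite{GiS}. Both are recalled for star-shaped domains in Section 2 of \cite{CGG1}. The constant in (S4) is uniform in $\Sg$ and $p$ for the following reason. The map in question is multiplication by the image of the unit at action level $b-a$. For the ball this image vanishes above the least period, over any field. The transfer map from the ball preserves the unit and the filtration, so the image vanishes for $\Sg$ as well.

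The next lemma separates one closed characteristic from the others of the same period.

\medskip

{\bf Lemma 2.3.} {\it Let $\Sg$ be smooth, $0<a<c<b$ and $[a,b]\cap\cS(\Sg)=\{c\}$. Assume that the closed characteristics of period $c$ are non-degenerate, and let $x$ be one of them. Then there is a smooth family $\Sg^\epsilon$ with $\Sg^0=\Sg$ such that, for small $\epsilon>0$, the number $c'=(1-\epsilon/2)c$ is not in $\cS(\Sg^\epsilon)$ and}
$$ \dim\SH^{c'}(\Sg^\epsilon)=\dim\SH^a(\Sg)+\dim\SH(x)-2\,\rank\big(\delta|_{\SH(x)}\big). $$

{\bf Proof.} Distinct closed characteristics of period $c$ have disjoint images. Choose a smooth function $\rho:\Sg\to[0,1]$ equal to $1$ near $x$ and to $0$ near the others. Let $\Sg^\epsilon=\{\sqrt{1-\epsilon\rho(y)}\,y\mid y\in\Sg\}$. Its contact form pulls back to $(1-\epsilon\rho)\alpha$. By non-degeneracy, for small $\epsilon$ its closed orbits with period in $[a,b]$ are the same curves as before. The period of $x$ becomes $(1-\epsilon)c$, and the others keep the period $c$.

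By (S2), the sequences (\ref{2.2}) of $\Sg$ and $\Sg^\epsilon$ are identified. The Floer trajectories defining $\SH^{(a,b)}(\Sg^\epsilon)$, and the continuation trajectories identifying it with $\SH^{(a,b)}(\Sg)$, have energy tending to $0$ with $\epsilon$ and with the auxiliary perturbation of the Hamiltonian. By compactness, for small $\epsilon$ none of them joins two different closed characteristics. This is the same argument that gives the splitting in (S1). So that splitting persists for $\Sg^\epsilon$ and is respected by the identification. The summand of $x$ is $\SH^{(a,c')}(\Sg^\epsilon)$. By naturality, the connecting map of $\Sg^\epsilon$ for the pair $(a,c')$ is $\delta|_{\SH(x)}$. Now apply (\ref{2.3}). \hfill\hb

\medskip

Since $\Sg$ in (F) is only $C^3$, we approximate it.

\medskip

{\bf Lemma 2.4.} {\it Assume (F). There are smooth $\Sg_\nu\in\cH_{st}(2n)$, $\nu\in\N$, all contained in one ball, such that the closed characteristics of period at most $\nu$ on $\Sg_\nu$ are non-degenerate and correspond bijectively to those on $\Sg$, with the same periods, multiplicities and indices.}

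\medskip

{\bf Proof.} Radial projection identifies $\alpha$ with $f\alpha_0$, where $\alpha_0$ is the contact form of the unit sphere and $f>0$ is $C^3$. A $C^2$-small change of $f$ gives a $C^1$-small change of the Reeb field. Fix $R'\notin\cS$ larger than $\nu$ and all $\tau_j$. By the implicit function theorem and compactness, the following holds for every $\tilde f$ in a $C^2$-neighborhood of $f$. Each $(\tau_j,y_j)$ continues to a nearby prime orbit $(\tilde\tau_j,\tilde y_j)$ of $\tilde f\alpha_0$. The orbits of period at most $R'$ are exactly the $\tilde y_j^m$ with $m\tau_j<R'$. They are non-degenerate and have the indices of the $y_j^m$.

Fix smooth functions $\rho_j$ with disjoint supports and $\rho_j=1$ near $y_j$. If $\tilde f$ is smooth and close enough to $f$, then $\tilde f\cdot\big(1+\sum_j(\tau_j/\tilde\tau_j-1)\rho_j\big)$ is still in the above neighborhood. For this function the curve $\tilde y_j$ is a closed orbit of period exactly $\tau_j$. Let $\Sg_\nu$ be the corresponding hypersurface. \hfill\hb

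\medskip

For $t\in(0,\nu)\setminus\cS$ put $P^\nu_t(z)=\sum_k\dim\SH^t_k(\Sg_\nu)\,z^k$.

\medskip

{\bf Lemma 2.5.} (cf. Theorem C of \cite{CGG2}) {\it Assume (F). There are constants $C$, $\beta_0$ and $K\ge n$, independent of $p$, $\nu$ and $t$, such that $P_t^\nu(1)\le\beta_0$, and such that for $t>C$ each exponent $k$ of $P^\nu_t$ satisfies $|k-s_jt|\le K$ for some $j$.}

\medskip

{\bf Proof.} Let $C=C_0+1$, with $C_0$ from (S4). Filter $\SH^t(\Sg_\nu)$ by the images of $\SH^a(\Sg_\nu)$, $a\le t$. By (\ref{2.2}) and (S1), when $a$ passes a period $c$ the image grows by a subquotient of $\bigoplus_{\tau(x)=c}\SH(x)$. By (S4) the image is zero for $a<t-C_0$. Hence, coefficientwise,
\begin{equation}
P^\nu_t(z)\le z^n+(1+z)\sum_{t-C<m\tau_j<t}z^{\mu(y_j^m)}, \label{2.4}
\end{equation}
and the term $z^n$ can be dropped when $t>C$. We have $|\mu(y_j^m)-s_jm\tau_j|\le n-1$ by (\ref{3.2}) below. So we may take $\beta_0=1+2\sum_j(C/\tau_j+1)$ and $K=n+C\bar s$. \hfill\hb

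\medskip

The polynomial $P^\nu_t$ depends only on the component of $(0,\infty)\setminus\cS$ containing $t$. By (\ref{2.4}) it takes finitely many values as $\nu$ varies. For each $p$ we choose a diagonal subsequence of the $\nu$ along which, for every $t\notin\cS$, the polynomial $P^\nu_t$ is eventually constant. We call this constant value $P_t(z)$. It depends on $p$ and satisfies the bounds of Lemma 2.5.

\section{Index iteration theory for non-degenerate closed characteristics}

For non-degenerate orbits, the iteration formula of Y. Long takes the following form.

\medskip

{\bf Theorem 3.1.} (cf. Theorem 8.3.1 of \cite{Lon} and Lemma 3.3 of \cite{HuL}) {\it Let $y$ be a prime closed characteristic on a non-degenerate $\Sg\in\cH_{st}(2n)$. There are integers $h$ and $0\le r\le n-1$ and irrational numbers $\theta_1,\ldots,\theta_r\in(0,1)$ such that
\begin{equation}
\mu(y^m)=mh+\sum_{l=1}^r\big(2[m\theta_l]+1\big),\qquad\forall\,m\in\N. \label{3.1}
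\end{equation}
The numbers $2\pi\theta_l$ are the angles of the $2\times2$ rotation blocks in the basic normal form of the linearized return map. If $r=n-1$, then $h$ is even.}

\medskip

Thus $y$ is alternating exactly when $h$ is odd. Moreover $\hat i(y)=h+2\sum_l\theta_l$, and
\begin{equation}
\mu(y^m)=m\hat i(y)+g(m),\qquad g(m)=\sum_{l=1}^r\big(1-2\{m\theta_l\}\big),\qquad|g(m)|\le n-1. \label{3.2}
\end{equation}
Under (F) we write $h_j$, $r_j$ and $\theta_{jl}$ for the data of $y_j$.

The next lemma is a version of the common index jump theorem of \cite{LoZ} and \cite{DLLW2} in which the periods are synchronized, as in the index recurrence theorem of \cite{CGG1}. We give the proof because we need bounded gaps and must allow zero mean indices.

\medskip

{\bf Lemma 3.2.} {\it Assume (F), and let $\bar m\in\N$ and $\eta>0$. There are $\Lambda>0$ and a set $\cR\subset(0,\infty)$, meeting every subinterval of $(0,\infty)$ of length $\Lambda$, with the following property. For each $T\in\cR$ there are even integers $k_j>\bar m$ and $d_j$, $1\le j\le q$, such that
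\begin{gather}
|k_j\tau_j-T|<\eta,\qquad|d_j-s_jT|<\tfrac12,\qquad|d_j-k_j\hat i(y_j)|<\tfrac12, \label{3.3}\\
\mu(y_j^{k_j\pm m})=d_j\pm\mu(y_j^m),\qquad1\le m\le\bar m. \label{3.4}
\end{gather}
In particular, $s_i=s_j$ implies $d_i=d_j$.

If $1,\theta_{11},\ldots,\theta_{1r_1}$ are linearly independent over $\Q$, then each of the numbers $-r_1,-r_1+2,\ldots,r_1$ equals $\mu(y_1^{k_1})-d_1$ for arbitrarily large $T\in\cR$.}

\medskip

{\bf Proof.} Consider the vector $\gamma(T)$ with components $T/(2\tau_j)$ and $T\theta_{jl}/\tau_j$, for all $j$ and $l$, taken modulo $1$. The closure $\Gamma$ of $\gamma(\R)$ is a torus, and the translation flow of $\gamma$ on it is minimal. So the times at which $\gamma$ visits a given non-empty open subset of $\Gamma$ have bounded gaps. Let $V\subset\Gamma$ be the set where all components are at distance less than $\epsilon$ from $0$. Let $\cR$ consist of all sufficiently large $T$ with $\gamma(T)\in V$.

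For $T\in\cR$ write $T/(2\tau_j)=k_j/2+u_j$ and $T\theta_{jl}/\tau_j=w_{jl}+u_{jl}$, with $k_j$ even, $w_{jl}\in\Z$ and $|u_j|,|u_{jl}|<\epsilon$. Then
$$ k_j\theta_{jl}=w_{jl}+v_{jl},\qquad v_{jl}=u_{jl}-2\theta_{jl}u_j,\qquad0<|v_{jl}|<3\epsilon. $$
The even integer $d_j=k_jh_j+2\sum_lw_{jl}$ equals $k_j\hat i(y_j)-2\sum_lv_{jl}$. Hence (\ref{3.3}) holds for small $\epsilon$. If also $3\epsilon<\|m\theta_{jl}\|$ for all $j$, $l$ and $1\le m\le\bar m$, then $[(k_j\pm m)\theta_{jl}]=w_{jl}+[\pm m\theta_{jl}]$. Together with (\ref{3.1}) this gives (\ref{3.4}).

Similarly $\mu(y_1^{k_1})=d_1+\sum_l{\rm sign}(v_{1l})$. Under the independence assumption, Kronecker's theorem shows that the components with $j=1$ define a surjective homomorphism $\Gamma\to(\R/\Z)^{r_1+1}$. Such a homomorphism is open. So every choice of signs of the numbers $u_{1l}-2\theta_{1l}u_1$ occurs on a non-empty open subset of $V$. This proves the last claim. \hfill\hb

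\medskip

The next lemma uses a Fourier method familiar from the study of bounded remainder sets (cf. \cite{Pet}).

\medskip

{\bf Lemma 3.3.} {\it Let $g$ be as in (\ref{3.2}), and let $\cG$ be $\N$ or $2\N-1$. Put $f(m)=g(m)$ for $m\in\cG$ and $f(m)=0$ otherwise, and let $S(m)=f(1)+\cdots+f(m)$. Then $S(m)=o(m)$. If $S$ is bounded, then $f=0$.}

\medskip

{\bf Proof.} For a bounded sequence $u$ and $\lambda\in\R/\Z$, let $c_u(\lambda)$ be the limit of $\frac1k\sum_{m=1}^ku(m)e(-m\lambda)$ as $k\to\infty$, when it exists. In $L^2(\R/\Z)$ we have
$$ 1-2\{x\}=\sum_{w\in\Z\setminus\{0\}}\frac{e(wx)}{\pi\sqrt{-1}\,w}. $$
Each sequence $m\theta_l$ is uniformly distributed modulo $1$. So $g$, and hence $f$, is a limit of trigonometric polynomials in $m$ with respect to the mean square seminorm. Therefore all $c_f(\lambda)$ exist, the mean of $f^2$ equals $\sum_\lambda|c_f(\lambda)|^2$, and
\begin{equation}
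c_g(\lambda)=\sum_{\substack{1\le l\le r,\ w\ne0\\ w\theta_l=\lambda\ {\rm in}\ \R/\Z}}\frac1{\pi\sqrt{-1}\,w},\qquad
c_f(\lambda)=\begin{cases}c_g(\lambda),&\cG=\N,\\ \frac12\big(c_g(\lambda)-c_g(\lambda+\frac12)\big),&\cG=2\N-1.\end{cases} \label{3.5}
\end{equation}
Each $l$ contributes at most one term to the sum. By (\ref{3.5}), $c_f$ vanishes at rational points. In particular $c_f(0)=0$, that is, $S(m)=o(m)$.

Now let $S$ be bounded, and suppose $c_f(\lambda)\ne0$ for some $\lambda$, which must be irrational. Consider the orders of $\lambda$ and $\lambda+\frac12$ in the groups $\R/(\Z+\Z\theta_l)$, $1\le l\le r$. Let $Q\in\N$ be an even common multiple of those orders which are finite. Let $N\in\N$ with $N\equiv1\pmod Q$, and let $\lambda'\in\{\lambda,\lambda+\frac12\}$. Then $N\lambda'$ lies in $\Z+\Z\theta_l$ if and only if $\lambda'$ does. Also $N\lambda+\frac12=N(\lambda+\frac12)$ in $\R/\Z$. So (\ref{3.5}) gives
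$$ c_f(N\lambda)=c_f(\lambda)/N. $$
Since $Q\lambda$ is irrational, Theorem 440 of \cite{HaW} gives infinitely many $v\in\N$ with $\|vQ\lambda+\lambda\|<3/v$. The corresponding numbers $N=1+vQ$ satisfy $\|N\lambda\|<6Q/N$. Summation by parts gives $c_S(\omega)=c_f(\omega)/(1-e(-\omega))$ for $\omega\ne0$. Hence
$$ |c_S(N\lambda)|\ge\frac{|c_f(\lambda)|}{2\pi N\|N\lambda\|}\ge\frac{|c_f(\lambda)|}{12\pi Q} $$
at infinitely many distinct points $N\lambda$. This contradicts Bessel's inequality $\sum_{\omega\ne0}|c_S(\omega)|^2\le\sup S^2$.

So all $c_f(\lambda)$ vanish, and $f^2$ has mean zero. Suppose $f(m_0)\ne0$. No $m_0\theta_l$ is an integer, so $|f(m_0+2k)|>|f(m_0)|/2$ whenever all $\|2k\theta_l\|$ are small enough. Such $k\in\N$ have bounded gaps. Then $f^2$ has positive mean, a contradiction. \hfill\hb

\section{Proofs of the main theorems}

Theorems 1.1 and 1.3 are trivial if $\cT(\Sg)$ is infinite, so we assume (F) throughout this section. The proofs take two steps.

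\medskip

{\bf Step A:} {\it Proof of Theorem 1.2, given in Lemmas 4.1--4.4.}

\medskip

For $c\in\cS$ let $P_{c-}$ and $P_{c+}$ be the values of $P_t$ for $t$ just below and just above $c$.

\medskip

{\bf Lemma 4.1.} {\it For each odd prime $p$ there is a compact interval $I\subset(0,\infty)$ of positive length with the following property. If $\kappa\in\N$ and $c\in\cS\setminus p\cS$ is an interior point of $p^\kappa I$, then}
\begin{equation}
P_{c+}(z)-P_{c-}(z)=(z-z^{-1})\sum_{x\ {\rm good},\ \tau(x)=c}z^{\mu(x)}. \label{4.1}
\end{equation}

{\bf Proof.} By Lemma 2.5, the integer $P_t(1)$ attains a maximum $\beta$ on $(0,\infty)\setminus\cS$. Choose $I$ inside a component on which $P_t(1)=\beta$. If $t\in p^\kappa I\setminus\cS$, then none of $t/p,\ldots,t/p^\kappa$ is a period. So (S5) and the maximality of $\beta$ give $P_t(1)=\beta$.

Choose $a<c<b$ in $p^\kappa I$ with $[a,b]\cap\cS=\{c\}$. Fix $\nu$ in our subsequence so large that $P_t^\nu$ is defined and equals $P_t$ for all $t\in I\cup\{a,b\}$. Let $x_1,\ldots,x_\ell$ be the good closed characteristics of period $c$ on $\Sg_\nu$, and let $\delta$ be the map in (\ref{2.2}) for $\Sg_\nu$. Since $P_a(1)=P_b(1)$, (\ref{2.3}) and (S1) give
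\begin{equation}
\rank\,\delta=\ell. \label{4.2}
\end{equation}

{\bf Claim.} {\it Each restriction $\delta|_{\SH(x_i)}$ has rank at most $1$.}

Suppose one of them has rank $2$. Apply Lemma 2.3 to $\Sg_\nu$ and this $x_i$. For small $\epsilon$ we get a hypersurface $\Sg_\nu^\epsilon$ and a number $c'\in p^\kappa I$, which is not one of its periods, with $\dim\SH^{c'}(\Sg_\nu^\epsilon)=\beta-2$. For small $\epsilon$ the compact interval $I$ also stays free of periods during the deformation. So $\dim\SH^{c'/p^\kappa}(\Sg_\nu^\epsilon)=\beta$ by (S2). This contradicts (S5), applied $\kappa$ times to $\Sg_\nu^\epsilon$, and proves the Claim.

\medskip

By the Claim and (\ref{4.2}), each restriction has rank exactly $1$, and their images are linearly independent. Since $c\notin p\cS$, the multiplicity $m_i$ of $x_i$ is invertible in $\F_p$. If $\delta\check x_i$ were zero, (S3) would give $m_i\delta\hat x_i=\pm\Delta\delta\check x_i=0$, and the rank would be $0$. Thus $\delta\check x_i\ne0$. As $\check x_i$ and $\hat x_i$ have different degrees and the rank is $1$, we get $\delta\hat x_i=0$.

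So $\ker\delta$ has a basis in the degrees $\mu(x_i)+1$, and the image of $\delta$ has a basis in the degrees $\mu(x_i)-1$. Now (\ref{4.1}) follows from the exactness of (\ref{2.2}). \hfill\hb

\medskip

{\bf Lemma 4.2.} {\it All $\hat i(y_j)$ are positive, and (\ref{1.3}) holds for every class $\cC$.}

\medskip

{\bf Proof.} Fix $L>\hat\tau$ with $L\notin\cS$. Apply Lemma 3.2 with $\bar m\ge L/\hat\tau$ and $\eta<\min\{\hat\tau/2,{\rm dist}(L,\cS)\}$ to get $\cR$ and $\Lambda$. Then choose an odd prime $p$ with
$$ p\hat\tau>(q+1)(\Lambda+L), $$
and take $I$ from Lemma 4.1. An open interval of length $p\hat\tau$ contains at most $q$ points of $p\cS$, so it has a subinterval of length greater than $\Lambda+L$ which misses $p\cS$. The length and the left endpoint of $p^\kappa I$ tend to infinity with $\kappa$. Hence there are arbitrarily large $T\in\cR$ such that $[T,T+L]\subset p^\kappa I\setminus p\cS$ for some $\kappa$.

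Take such a $T>C$, and put $t_0=T+\hat\tau/2$ and $t_1=T+L$. By (\ref{3.3}) and the choice of $\eta$, neither number is a period, and the closed characteristics with period in $(t_0,t_1)$ are the $y_j^{k_j+m}$ with $0<m\tau_j<L$. Since $k_j$ is even, $y_j^{k_j+m}$ is good exactly when $y_j^m$ is. Summing (\ref{4.1}) over these periods and using (\ref{3.4}), we get
\begin{equation}
P_{t_1}(z)-P_{t_0}(z)=(z-z^{-1})\sum_{j=1}^qz^{d_j}\sum_{m\in\cG(y_j),\ m\tau_j<L}z^{\mu(y_j^m)}. \label{4.3}
\end{equation}

Let $K'=K+\bar s\hat\tau+1$, which does not depend on $L$, $p$ or $T$. By Lemma 2.5 and (\ref{3.3}), each exponent of $P_{t_0}$ is within $K'$ of some $d_j$, and each exponent of $P_{t_1}$ is within $K'$ of some $d_j+s_jL$. In both cases it lies in
$$ E_j=[d_j-\bar sL-K',\ d_j+\bar sL+K']. $$
By (\ref{3.2}), so do the exponents of the $j$-th term on the right of (\ref{4.3}). If $s_i=s_j$ then $E_i=E_j$. We take $T$ so large that $E_i\cap E_j=\emptyset$ whenever $s_i\ne s_j$.

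Fix a class $\cC$ and $y_j\in\cC$, and write $s=s_j$. In (\ref{4.3}) keep only the powers $z^k$ with $k\in E_j$ and $k\equiv\mu(y_j)+1\pmod2$, and divide by $z^{d_j}$. Since $d_j$ is even, exactly the terms of $\cC$ remain on the right. We obtain
\begin{equation}
B_L(z)-A_L(z)=(z-z^{-1})M_\cC^L(z),\qquad
M_\cC^L(z)=\sum_{y\in\cC}\ \sum_{m\in\cG(y),\ m\tau(y)<L}z^{\mu(y^m)}. \label{4.4}
\end{equation}
Here $A_L$ and $B_L$ come from $P_{t_0}$ and $P_{t_1}$, so their coefficients are non-negative integers. The exponents of $A_L$ lie in $[-K',K']$, and those of $B_L$ lie in $[sL-K',sL+K']$. Setting $z=1$ gives $A_L(1)=B_L(1)\le\beta_0$. Differentiating (\ref{4.4}) at $z=1$ gives
$$ 2M_\cC^L(1)=B_L'(1)-A_L'(1)\le A_L(1)(sL+2K'). $$
The left side tends to infinity with $L$, while $\beta_0$ and $K'$ are fixed. Hence $s>0$. As $\cC$ was arbitrary, all mean indices are positive.

By (\ref{3.2}), $M_\cC$ is now a well-defined non-zero Laurent series. As $L\to\infty$ we have $M_\cC^L\to M_\cC$ and $B_L\to0$ coefficientwise. So $A_L$ converges coefficientwise to $(z^{-1}-z)M_\cC(z)$. This limit is therefore a non-zero Laurent polynomial with non-negative integer coefficients. Writing it as $z^{n_1}+\cdots+z^{n_D}$ gives (\ref{1.3}). \hfill\hb

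\medskip

By (\ref{1.3}), every sufficiently large integer with the index parity of $\cC$ is the index of exactly $D_\cC$ good iterates of elements of $\cC$.

\medskip

{\bf Lemma 4.3.} {\it The identities (\ref{1.4}) hold.}

\medskip

{\bf Proof.} Put $z=e^{-\sigma}$ in (\ref{1.3}) and let $\sigma\to0^+$. The right side is
$$ \frac{1}{2\sinh\sigma}\sum_{l=1}^De^{-\sigma n_l}=\frac D{2\sigma}-\frac12\sum_{l=1}^Dn_l+o(1). $$
For $y\in\cC$, (\ref{3.2}) gives $e^{-\sigma\mu(y^m)}=e^{-\sigma m\hat i(y)}\big(1-\sigma g(m)+O(\sigma^2)\big)$ uniformly in $m$. We have $S(m)=o(m)$ by Lemma 3.3, so Abel summation gives $\sigma\sum_{m\in\cG(y)}g(m)e^{-\sigma m\hat i(y)}\to0$. Up to $o(1)$, the contribution of $y$ to the left side is therefore
$$ \sum_{m\in\cG(y)}e^{-\sigma m\hat i(y)}=
\begin{cases}\dfrac1{\sigma\hat i(y)}-\dfrac12+o(1),&\cG(y)=\N,\\[3mm]
\dfrac1{2\sigma\hat i(y)}+o(1),&\cG(y)=2\N-1.\end{cases} $$
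Comparing the coefficients of $1/\sigma$ and the constant terms gives (\ref{1.4}). \hfill\hb

\medskip

{\bf Lemma 4.4.} {\it If $\cC=\{y\}$, then $D_\cC=1$, $\hat i(y)\in\{1,2\}$ and $\mu(y^m)=m\hat i(y)$ for $m\in\cG(y)$.}

\medskip

{\bf Proof.} Let $D=D_\cC$. Enumerate $\cG(y)$ as $m_k=k$ or $m_k=2k-1$, $k\in\N$. By (\ref{1.4}), $\hat i(y)$ is $2/D$ or $1/D$ respectively. So $m_k\hat i(y)-2k/D$ is constant, and the numbers $\mu_k=\mu(y^{m_k})$ satisfy $\mu_k=2k/D+O(1)$.

Let $\mu_k^*$ be the non-decreasing rearrangement of this sequence, with $\mu_k=\mu^*_{\pi(k)}$ for a bijection $\pi$ of $\N$. By (\ref{1.3}), $\mu^*_{k+D}=\mu^*_k+2$ for large $k$. Hence $\mu_k^*-m_k\hat i(y)$ is eventually periodic, and $\pi(k)-k$ is bounded. So the sets $\{1,\ldots,N\}$ and $\pi(\{1,\ldots,N\})$, which have the same size, differ only within a bounded distance of $N$. It follows that $\sum_{k\le N}\mu_k=\sum_{k\le N}\mu_k^*+O(1)$. Therefore
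$$ \sum_{k=1}^Ng(m_k)=\sum_{k=1}^N\big(\mu_k^*-m_k\hat i(y)\big)+O(1)=cN+O(1) $$
for some constant $c$. The first assertion of Lemma 3.3 gives $c=0$, and the second then gives $g(m_k)=0$ for all $k$. So the indices $\mu_k=m_k\hat i(y)$ are pairwise distinct. This forces $D=1$, and hence $\hat i(y)\in\{1,2\}$. \hfill\hb

\medskip

This completes the proof of Theorem 1.2.

\medskip

{\bf Step B:} {\it Proofs of Theorems 1.1 and 1.3.}

\medskip

The sign of $\hat\chi$ is constant on each class, and we call the class positive or negative accordingly. Let $q_\pm$ be the number of prime closed characteristics with $\pm\hat\chi>0$, and let $a_\pm\le q_\pm$ be the number of non-alternating ones among them. Let $D_+$ and $D_-$ be the sums of $D_\cC$ over the positive and the negative classes. Given (\ref{1.4}), the identity in the next lemma is the resonance identity, and the inequality is a form of Lemma 4.1 of \cite{FaZ}. Both follow quickly from Theorem 1.2.

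\medskip

{\bf Lemma 4.5.} {\it We have $D_+=D_-+1$ and $n\le a_+-a_-+D_-$.}

\medskip

{\bf Proof.} Theorem 2.1 applies by Lemma 4.2. The numbers $M_k$, and hence $U_k$, vanish for very negative $k$. So (\ref{2.1}) gives $U_k=\sum_{i\le k}(-1)^{k-i}(M_i-b_i)$. Let $k\equiv n\pmod2$ be large.

A term $z^{n_l+1}/(1-z^2)$ of a negative class has $n_l+1\equiv n\pmod 2$, and it contributes $(k+1-n_l)/2$ to this sum. A term of a positive class has $n_l\equiv n\pmod 2$, and it contributes $-(k-n_l)/2$. The $b_i$ contribute $(k-n)/2$. Using the second identity in (\ref{1.4}), we get
$$ 2U_k=k(D_--D_++1)+a_+-a_-+D_--n. $$
Since $0\le U_k\le M_k=D_-$ for all such $k$, both assertions follow. \hfill\hb

\medskip

{\bf Proof of Theorem 1.1.} It suffices to show that $q\le3$ implies $q\ge n$. We have $q_+\ge1$ because $D_+\ge1$. So there are three cases.

{\bf Case 1.} {\it $q_-=0$.} Then $D_-=a_-=0$, and Lemma 4.5 gives $n\le a_+\le q$.

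{\bf Case 2.} {\it $q_-=1$.} The only negative class has one element, so $D_-=1$ by Lemma 4.4. Lemma 4.5 gives $n\le a_++1\le q$.

{\bf Case 3.} {\it $q_-=2$ and $q_+=1$.} Now Lemma 4.4 gives $D_+=1$, so $D_-=0$ by Lemma 4.5. But there is a negative class $\cC$, and $D_\cC\ge1$. So this case does not occur. \hfill\hb

\medskip

For Theorem 1.3 (i) we count iterates in reflected degrees, as is usual with common index jumps (cf. \cite{DLLW1} and \cite{FaZ}). Theorem 1.2 makes the result independent of the jump.

\medskip

{\bf Lemma 4.6.} {\it If $y_1$ is as in Theorem 1.3 (i), then its class $\cC$ has at least $n$ elements.}

\medskip

{\bf Proof.} The eigenvalues of the linearized return map of $y_1$ are simple and lie on the unit circle. So $r_1=n-1$, the orbit $y_1$ is non-alternating, $\mu(y_1)\equiv n-1\pmod2$, and $1,\theta_{11},\ldots,\theta_{1r_1}$ are linearly independent over $\Q$.

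Apply Lemma 3.2 with $\eta=1$ and $\bar m\ge2n/\min_j\hat i(y_j)$. For $T\in\cR$ let $d$ be the common value of the $d_j$ on $\cC$. For $c\in\{1-n,3-n,\ldots,n-1\}$, let $Z_c(T)$ be the number of non-alternating $y_j\in\cC$ with $\mu(y_j^{k_j})=d+c$.

Let $y_j\in\cC$. By (\ref{3.2}) and (\ref{3.3}), $\mu(y_j^{k_j+m})=d+c$ implies $|m|\le\bar m$, and $\mu(y_j^m)=\pm c$ implies $m\le\bar m$. Write $M_{\cC,k}$ for the coefficient of $z^k$ in $M_\cC$. Counting the good iterates $y_j^{k_j+m}$ of index $d+c$ with $m>0$, $m<0$ and $m=0$, and using (\ref{3.4}), we get
$$ M_{\cC,d+c}=M_{\cC,c}+M_{\cC,-c}+Z_c(T). $$
For large $T$ the left side equals $D_\cC$. So $Z_c(T)$ is the same for all large $T\in\cR$. By the last part of Lemma 3.2, it is at least $1$ for each of the $n$ values of $c$. Hence ${}^{\#}\cC\ge\sum_cZ_c(T)\ge n$. \hfill\hb

\medskip

{\bf Proof of Theorem 1.3.} Lemma 4.6 proves the theorem under (i). Under the other conditions it suffices, by Lemma 4.5, to show $D_--a_-\le q_-$.

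Under (ii) every negative class has one element, so $D_-=q_-$ by Lemma 4.4.

Under (iii), Lemma 4.2 shows that $\hat i(y)\ge1$ whenever $\hat\chi(y)<0$. By (\ref{1.4}),
$$ D_--a_-=\sum_{\hat\chi(y)=-1}\Big(\frac2{\hat i(y)}-1\Big)+\sum_{\hat\chi(y)=-1/2}\frac1{\hat i(y)}\le q_-. $$

Under (iv) we have $M_k=0$ for some $k\ge1$. By (\ref{1.3}), $M_i\le M_{i+2}$ for all $i$. If $k$ is odd, this gives $M_1=0$. If $k$ is even, it gives $M_0=M_2=0$, and then $M_1=0$ by (\ref{2.1}). In both cases $M_{-1}=M_1=0$, so $M_0=0$ by (\ref{2.1}). Therefore all $n_l$ in (\ref{1.3}) are at least $1$, and (\ref{1.4}) gives $D_-\le a_-$. \hfill\hb

\medskip

{\bf Remark 4.7.} The following formal example shows where the argument stops. Let $n\ge5$, let $N'$ be a large even integer, and put $N=N'+(-1)^n$. Choose irrational numbers $\xi_1,\xi_2,\zeta_1,\zeta_2\in(0,\frac12)$ with $1/\xi_1+1/\xi_2=N$ and $1/\zeta_1+1/\zeta_2=N'$. The four sequences
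$$ m\mapsto2[m\xi_i]+1,\qquad m\mapsto2[2m\zeta_i]-2[m\zeta_i]=2[m\zeta_i+\tfrac12],\qquad i=1,2, $$
have the form (\ref{3.1}) with $h$ even and $r\le2$. For $k\in\N$ we have $\sum_i[k/\xi_i]=kN-1$ and $\sum_i[(k-\frac12)/\zeta_i]=(k-\frac12)N'-1$. So the two pairs have the Morse series
$$ \frac{(N-1)z+z^3}{1-z^2}\qquad\mbox{and}\qquad\frac{(N'/2-1)+(N'/2+1)z^2}{1-z^2}. $$
Viewed as two classes, they satisfy all conclusions of Theorem 1.2. Solving (\ref{2.1}) gives $U_k=0$ for $k<0$ and $U_k=N'/2+O(n)$ uniformly for $k\ge0$. So for large $N'$ they satisfy the Morse inequalities as well. We do not claim that these data come from a hypersurface, but excluding them would require a further argument.

\end{document}
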